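\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{thmintro}{Theorem}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BC}{\mathbb C}
\newcommand{\BM}{\mathbb M}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
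\newcommand{\sV}{\mathsf V}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\En}{En}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Local terms in the arithmetic volume of a Shimura variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how the arithmetic volume of a proper Shimura variety of Hodge type depends on its integral structure. First, we show that the Hodge--Tate period map preserves normalized intersection numbers on special fibers. Next, we deduce that a change of integral structure at $p$ changes the volume by a quantity computed on the $p$-adic flag variety, with no restriction on the level or the ramification. Finally, we evaluate the local term at hyperspecial level. It is a combination of logarithmic derivatives of Euler factors of the motive of the group.
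\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Background}
A Shimura variety of Hodge type has an integral model for every lattice $\Lambda$ in its symplectic representation, and these models are related by level-changing maps. At parahoric level, their singularities are described by local models. He and Yu \cite{HY} determined the irreducible components of the special fibers of local models and the fibers of the maps between them. This paper concerns the numerical effect of a change of model. Arithmetic intersection numbers change by a sum over irreducible components of special fibers, weighted by degrees that are a priori global. Beyond parahoric level, even the components are not known in general.

The basic such number is the height $h(\Sh,\Lambda)$ of the Shimura variety with respect to its Hodge bundle, that is, its normalized arithmetic volume. The conjectures of Colmez \cite{Col} and of Maillot and R\"ossler \cite{MR}, together with the work of K\"ohler \cite{Koh}, lead one to expect a formula for it in terms of logarithmic derivatives of Artin $L$-functions. There are results of this kind for Shimura curves \cite{KRY}, for orthogonal Shimura varieties \cite{Hor}, and for unitary Shimura varieties of signature $(n-1,1)$ \cite{BH,Guo}. They rely on special divisors and on explicit integral models. Feng, Yun and Zhang \cite{FYZ} treat the analogous problem for shtukas.

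In dimension zero, Colmez explained the shape of the formula. He computed the valuations of the $p$-adic periods and found logarithmic derivatives of Euler factors, so that his conjecture is a product formula. We construct the corresponding local terms in every dimension, and compute them at the hyperspecial primes.

\subsection{Main Results}
Let $(G,X)$ be a Shimura datum of Hodge type whose Shimura varieties are proper of dimension $d$. Let $\omega$ be the Hodge line bundle, and let $\Fl$ be the flag variety of Hodge--Tate filtrations, with its Pl\"ucker line bundle $L$. The Hodge--Tate period map $\pi$ is not algebraic and exists only at infinite level. It nevertheless satisfies a $p$-adic form of Hirzebruch's proportionality principle.

\begin{thmintro}[Theorem \ref{thm:prop}]
Let $\CF$ be any $p$-adic integral model of $\Fl$. Let $\CX$ be a model of the Shimura variety at finite level for which $\pi$ induces a map of special fibers $\bar\pi:\CX_k\to\CF_k$. Then we have an equality of cycles
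\[
\frac{\bar\pi_*[\CX_k]}{\deg\omega^d}=\frac{[\CF_k]}{\deg L^d}.
\]
\end{thmintro}

Using this, we define in \S\ref{sec:2.2} a real number $e_p(\Lambda)$. It is the Monge--Amp\`ere energy of the valuation of the Hodge--Tate period of a $p$-divisible group, viewed as a function on the flag variety. It depends only on $\Lambda\otimes\BZ_p$ and on the flag varieties at the places above $p$.

\begin{thmintro}[Theorem \ref{thm:change}]
For any two lattices $\Lambda$ and $\Lambda'$,
\[
h(\Sh,\Lambda)-h(\Sh,\Lambda')=h(\Fl,\Lambda)-h(\Fl,\Lambda')+\sum_p\bigl(e_p(\Lambda)-e_p(\Lambda')\bigr)\log p.
\]
\end{thmintro}

Here $G$ may be wildly ramified, the stabilizers of the lattices need not be parahoric, and $p=2$ is allowed.

Our third result evaluates the local term. Let $\sV=\bigoplus_j\sV_j$ be the space of fundamental invariants of the Weyl group. This is the graded Artin representation underlying Gross's motive of $G$ \cite{Gro}. In \S\ref{sec:3.1} we define explicit numbers $m_{j,\chi}$, indexed by the irreducible constituents $\chi$ of $\sV_j$ and independent of $p$. Let $g$ be the dimension of the abelian varieties being parametrized.

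\begin{thmintro}[Theorem \ref{thm:hyp} and Corollary \ref{cor:euler}]
If the closure of $G$ in $\GL(\Lambda\otimes\BZ_p)$ is reductive, then
\[
e_p(\Lambda)\log p=-g\,\frac{\zeta_p'(1)}{\zeta_p(1)}+\sum_{j,\chi}m_{j,\chi}\,\frac{L_p'(j,\chi)}{L_p(j,\chi)}.
\]
\end{thmintro}

Thus, after the local terms are subtracted, the difference between the heights of $\Sh$ and $\Fl$ is a constant independent of the integral structure. We do not determine this constant; in dimension zero, that is the subject of Colmez's conjecture. Nor do we give a closed formula for $e_p(\Lambda)$ at the remaining primes, where it is given by the local integral \eqref{eq:e}.

The main tools are Zariski's lemma and the prismatic cohomology of the universal abelian scheme. The iteration of Frobenius in \S\ref{sec:3.4} is modeled on Colmez's computation \cite{Col}. Writing $c_1^{d+1}$ in terms of Weyl group invariants is familiar from \cite{Koh,WZ}, and the resulting operator on $\sV$ is the one used for shtukas in \cite{FYZ}. Esnault and Harris \cite{EH} have earlier applied the period map to $\ell$-adic Chern classes of automorphic bundles.

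\section{Proportionality}

\subsection{Shimura data}\label{sec:1.1}
Fix an embedding of $(G,X)$ into a Siegel datum of genus $g$, and let $V$ be the dual of the symplectic representation. We assume that $G^{\mathrm{ad}}$ is anisotropic over $\BQ$. Let $E$ be the reflex field. Levels are always sufficiently small, and we shrink them freely. A lattice $\Lambda\subset V$ gives an abelian scheme $A_\Lambda$ over the Shimura variety with first cohomology $\Lambda$. The $A_\Lambda$ are canonically quasi-isogenous, so they have the same bundle $\Omega$ of invariant differentials. Put $\omega=\det\Omega$.

Let $\mu$ be a Hodge cocharacter, normalized to have weight $0$ on $H^{0,1}$ and weight $1$ on $H^{1,0}$. Write $V_0\oplus V_1$ for its weight decomposition, $M$ for its centralizer, and $P$ for the stabilizer of $V_0$. The orbit of $V_0$ is a closed subvariety $\Fl\subset\Gr(V)_E$. Let $\CQ$ be the tautological quotient bundle on it, and put $L=\det\CQ$.

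Fix a prime $p$. Let $C=\BC_p$, with residue field $k$ and valuation normalized by $v(p)=1$. Fix an embedding $\iota:E\to C$, and trivialize Tate twists by a compatible system of roots of unity $\zeta_{p^n}$. Fix the level away from $p$. We write $S_K$ for the base change along $\iota$ of the Shimura variety of level $K\subset G(\BQ_p)$, and we also regard $\Fl$ over $C$.

We use the following results of Scholze and Caraiani--Scholze.

\begin{theorem}[{\cite[Theorem IV.1.1]{Sch15}, \cite[Theorem 2.1.3]{CS}}]\label{thm:CS}
\leavevmode
\begin{enumerate}
\item There is a perfectoid space $\CS$ with $|\CS|=\varprojlim_K|S_K^{\mathrm{ad}}|$. It has a basis of affinoid perfectoids $\Spa(B,B^+)$ which are preimages of affinoids $\Spa(B_K,B_K^\circ)$, and for which $B^+$ is the $p$-adic completion of $\varinjlim B_K^\circ$.
\item The Hodge--Tate surjection $V\otimes\CO_\CS\to\Omega$ defines a morphism $\pi:\CS\to\Fl$. In particular, $\pi^*L=\omega$.
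\item The pullback by $\pi$ of the tautological $M$-torsor on $\Fl$ is the pullback of an algebraic $M$-torsor $\CE$ on $S_K$.
\end{enumerate}
\end{theorem}

We call the affinoids in (1) \emph{good}. They satisfy $B^+=B^\circ$, because an element of $B^\circ$ is congruent modulo $pB^+$ to a power-bounded element of some $B_K$.

\subsection{Intersection numbers on models}\label{sec:1.2}
Let $Y$ be a smooth projective scheme of pure dimension over a finite extension of $\breve\BQ_p$. A \emph{model} of $Y$ is a flat projective $\CO_F$-scheme $\CY$ with generic fiber $Y_F$, where $F\subset C$ is a further finite extension. We use intersection theory over $\CO_F$ as in \cite[\S20.1]{Ful}. Let $[\CY]$ be the fundamental cycle divided by $[F:\breve\BQ_p]$.

A \emph{vertical divisor} is a Cartier divisor $D$ supported on $\CY_k$. Put $[D]=D\cdot[\CY]$. Then $[\dv p]$ is the cycle $[\CY_k]$ of the special fiber. By \cite[Theorem 2.4]{Ful}, any two vertical divisors satisfy
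\begin{equation}\label{eq:sym}
c_1(\CO(D))\cap[D']=c_1(\CO(D'))\cap[D]\quad\text{in }A_*(\CY_k)_\BQ.
\end{equation}

The valuation of a local equation of $D$ is a continuous function $f_D$ on the Berkovich space $Y_C^{\an}$. The rational multiples of these functions are stable under taking maxima, and they are dense in the space of continuous functions \cite[Theorem 7.12]{Gub}.

Now let $Y$ be $S_K$ or $\Fl$, and let $\deg Y$ be $\deg\omega^d$ or $\deg L^d$, respectively. For line bundles $\CL_1,\dots,\CL_d$ on a model, the normalized Chambert-Loir measure \cite{CL} is the finitely supported signed measure on $Y_C^{\an}$ such that
\[
\int f_D\,\MA(\CL_1,\dots,\CL_d)=\frac{\deg\bigl(c_1(\CL_1)\cdots c_1(\CL_d)\cap[D]\bigr)}{\deg Y}.
\]
We write $\CL^{[j]}$ for $j$ copies of $\CL$. If $\CL=\CL'(D)$, define the \emph{energy}
\[
\En(\CL,\CL')=\frac1{d+1}\sum_{j=0}^d\int f_D\,\MA\bigl(\CL^{[j]},\CL'^{[d-j]}\bigr).
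\]
It follows from \eqref{eq:sym} that $\En(\CL,\CL')+\En(\CL',\CL'')=\En(\CL,\CL'')$. By the projection formula, these numbers do not change when we pass to a dominating model or shrink $K$. In particular, the measures on the spaces $S_K^{\an}$ define a measure on the compact space $\CS^{\an}=\varprojlim S_K^{\an}$.

\subsection{Descent to finite level}\label{sec:1.3}
An adic space of finite type, with the sheaf $\CO^+$, is the limit of its formal models \cite[Theorem 2.22]{Sch12}. The center of an admissible blow-up is defined modulo a power of $p$, so it is algebraic and defined over some $\CO_F$. Together with Theorem \ref{thm:CS}(1), this shows that
\[
(|\CS|,\CO^+/p^N)=\varprojlim_\CX\ \CX\otimes\BZ/p^N
\]
as locally ringed spaces. Here $\CX$ runs over the normal models of all the $S_K$. Hence the following objects descend to every sufficiently large $\CX$.
\begin{enumerate}
\item Finitely presented $\CO^+/p^N$-modules and maps between them.
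\item Locally free $\CO^+$-lattices in the pullback of a vector bundle on $S_K$. Indeed, relative to a lattice coming from a model, such a lattice is locally given by a matrix modulo a power of $p$.
\item For a model $\CF$ of $\Fl$, the map from $(|\CS|,\CO^+/p^N)$ to $\CF\otimes\BZ/p^N$ induced by $\pi$.
\end{enumerate}
By (3), we obtain a morphism $\bar\pi:\CX_k\to\CF_k$. By (2), a vertical divisor $D$ on $\CF$ gives a vertical divisor $\pi^*D$ on $\CX$, and a model $\CL$ of $L$ gives a model $\pi^*\CL$ of $\omega$. On special fibers, these line bundles are the pullbacks by $\bar\pi$.

\subsection{Main result}

\begin{theorem}\label{thm:prop}
For every model $\CF$ of $\Fl$, we have $\bar\pi_*[\CX_k]/\deg\omega^d=[\CF_k]/\deg L^d$.
\end{theorem}

\begin{proof}
The case $d=0$ is trivial, so let $d\ge1$. Denote the left side by $z(\CF)$. It is independent of $\CX$ and compatible with pushforward in $\CF$. We may therefore assume that $\CF$ is normal.

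Let $D$ be a vertical divisor on any model $\CF'$, and let $H$ be a line bundle on $\CF'$. Apply \eqref{eq:sym} on $\CX$ to $\pi^*D$ and the principal divisor $\dv p$. We obtain
\begin{equation}\label{eq:harm}
\deg\bigl(c_1(\CO(D))\,c_1(H)^{d-1}\cap z(\CF')\bigr)=0.
\end{equation}

By Lipman's theorem \cite{Lip}, the finitely many singular local rings of $\CF$ of dimension two are resolved by blow-ups and normalizations. This gives a model $\CF'\to\CF$ and a closed subset $\Sigma\subset\CF_k$ of dimension at most $d-2$ such that $\CF'$ is regular away from the preimage of $\Sigma$. Let $F_1,\dots,F_r$ be the components of $\CF'_k$ whose images in $\CF$ have dimension at least $d-1$. Enlarge $\Sigma$ so that it contains the images of the other components. After blowing up the $F_j$, which changes nothing away from $\Sigma$, there are vertical divisors $D_j$ equal to $F_j$ away from $\Sigma$.

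Let $H$ be very ample on $\CF$. Let $\CC\subset\CF'$ be the preimage of the intersection of $d-1$ hyperplanes with general reduction. Then $\CC$ does not meet the preimage of $\Sigma$, and it meets each $F_i$ in dimension one. So $\CC$ is the closure of its generic fiber. That fiber is connected, being a complete intersection of ample divisors of positive dimension in $\Fl$. As $\CO_F$ is henselian, $\CC_k$ is connected.

Put $b_{ij}=\deg(c_1(\CO(D_j))\,c_1(H)^{d-1}\cap[F_i])$. For $i\ne j$ we have $b_{ij}=b_{ji}\ge0$, with strict inequality if $F_i$ and $F_j$ meet on $\CC$. Hence the pairs with $b_{ij}>0$ form a connected graph. Let $a_i$ and $m_i$ be the multiplicities of $F_i$ in $z(\CF')$ and in $[\CF'_k]$. We have $\sum_im_ib_{ij}=0$ by \eqref{eq:sym}, and $\sum_ia_ib_{ij}=0$ by \eqref{eq:harm}. Therefore
\[
0=\sum_{i,j}a_ia_jb_{ij}=-\sum_{i<j}b_{ij}m_im_j\Bigl(\frac{a_i}{m_i}-\frac{a_j}{m_j}\Bigr)^2.
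\]
So $a_i/m_i$ is a constant $c$. Pushing forward gives $z(\CF)=c[\CF_k]$.

To find $c$, we may assume that $L$ has a model $\CL$ on $\CF$. Since $\pi^*\CL$ is a model of $\omega$, the cycle $z(\CF)$ has degree $1$ with respect to $\CL$. Thus $c=1/\deg L^d$.
\end{proof}

\begin{corollary}\label{cor:MA}
Let $\CL_1,\dots,\CL_d$ be models of powers of $L$. Then
\[
\pi_*\MA(\pi^*\CL_1,\dots,\pi^*\CL_d)=\MA(\CL_1,\dots,\CL_d).
\]
Moreover, $\pi:\CS^{\an}\to\Fl^{\an}$ is surjective.
\end{corollary}

\begin{proof}
Let $D$ be a vertical divisor on a normal model $\CF$. Near each generic point of $\CF_k$, it is a rational multiple of $\dv p$. Only the components of $\CX_k$ that dominate a component of $\CF_k$ contribute to $\bar\pi_*$. So Theorem \ref{thm:prop} gives
\[
\bar\pi_*[\pi^*D]/\deg\omega^d=[D]/\deg L^d.
\]
The first statement now follows from the projection formula.

The image of $\pi$ is compact. If it were a proper subset, there would be a nonzero effective vertical divisor $D$ with $f_D=0$ on the image. Then $\pi^*D=0$ and $[D]\neq0$, a contradiction.
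\end{proof}

\section{Changing the lattice}

\subsection{Main result}
Let $\Lambda\subset V$ be a lattice. Since $G^{\mathrm{ad}}$ is anisotropic, $A_\Lambda$ extends to an abelian scheme over a flat projective $\CO_E$-model of the Shimura variety \cite[\S4.1]{MP}. Let $\omega_\Lambda$ be its Hodge line bundle. Let $L_\Lambda$ be the Pl\"ucker line bundle on the closure of $\Fl$ in $\Gr(\Lambda)_{\CO_E}$.

Fix hermitian metrics on $\omega$ and $L$ that do not depend on $\Lambda$. For $\omega$, one may take the metric given by the polarization of $V$. Define
\[
h(\Sh,\Lambda)=\frac{\widehat{\deg}\,\hat c_1(\omega_\Lambda)^{d+1}}{(d+1)[E:\BQ]\deg\omega^d},\qquad
h(\Fl,\Lambda)=\frac{\widehat{\deg}\,\hat c_1(L_\Lambda)^{d+1}}{(d+1)[E:\BQ]\deg L^d}.
\]
The first number is independent of the level and of the model.

In \S\ref{sec:2.2} we attach a real number $e_\iota(\Lambda)$ to the $\BZ_p$-module $\Lambda_p=\Lambda\otimes\BZ_p$ and the subvariety $\Fl\otimes_{E,\iota}C$ of $\Gr(\Lambda_p)_C$. No other data enter its definition. Put
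\[
e_p(\Lambda)=\frac1{[E:\BQ]}\sum_{\iota:E\to\BC_p}e_\iota(\Lambda).
\]

\begin{theorem}\label{thm:change}
For any lattices $\Lambda,\Lambda'\subset V$, we have
\[
h(\Sh,\Lambda)-h(\Sh,\Lambda')=h(\Fl,\Lambda)-h(\Fl,\Lambda')+\sum_p\bigl(e_p(\Lambda)-e_p(\Lambda')\bigr)\log p.
\]
\end{theorem}

\subsection{The local term}\label{sec:2.2}
Let $C'$ be a complete algebraically closed extension of $C$, and let $x\in\Fl(C')$. By the classification of Scholze and Weinstein \cite[Theorem B]{SW}, there is a unique $p$-divisible group $H_x$ over $\CO_{C'}$ with $T_p(H_x^\vee)=\Lambda_p$ whose Hodge--Tate map
\[
\alpha_x:\Lambda_p\otimes\CO_{C'}\longrightarrow\omega_{H_x}
\]
induces the quotient $x$ after inverting $p$. Here $\omega_{H_x}$ is the module of invariant differentials. Let $u(x)$ be the valuation of the determinant of the inclusion $\operatorname{im}\alpha_x\subset\omega_{H_x}$. This is compatible with extension of $C'$, so it defines a function $u$ on $\Fl^{\an}$.

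The function $u$ is not of the form $f_D$ in general. Following the method of Bedford and Taylor, we define measures $\MA_j(\CL_\bullet)$ on $\Fl^{\an}$ by induction on $j$. Here $\CL_\bullet$ is a list of $d-j$ models of powers of $L$. Put $\MA_0=\MA$, and require that
\begin{equation}\label{eq:BT}
\int f_D\,\MA_j(\CL_\bullet)=\int f_D\,\MA_{j-1}(L_\Lambda,\CL_\bullet)+\int u\,\MA_{j-1}(\CO(D),\CL_\bullet)
\end{equation}
for every vertical divisor $D$. Finally, put
\begin{equation}\label{eq:e}
e_\iota(\Lambda)=\frac1{d+1}\sum_{j=0}^d\int u\,\MA_j\bigl(L_\Lambda^{[d-j]}\bigr).
\end{equation}

\begin{proposition}\label{prop:local}
The function $u$ is continuous, and \eqref{eq:BT} defines signed Radon measures. Moreover,
\[
e_\iota(\Lambda)=\En(\omega_\Lambda,\pi^*L_\Lambda).
\]
\end{proposition}

\begin{proof}
Write $\omega_\Lambda=(\pi^*L_\Lambda)(D_\Lambda)$ on a model $\CX$. The Hodge--Tate sequence of an abelian scheme over $\CO_{C'}$ agrees with that of its $p$-divisible group \cite[Proposition 4.15]{Sch13}. So the $p$-divisible group of $A_\Lambda$ at $y\in\CS(C')$ is $H_{\pi(y)}$. Also, the image of $\alpha_x$ is the fiber at $x$ of the tautological quotient on $\Gr(\Lambda_p)$. Hence
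\[
f_{D_\Lambda}=u\circ\pi.
\]
By Corollary \ref{cor:MA}, $\pi$ is a surjection of compact Hausdorff spaces. It is therefore a quotient map, and $u$ is continuous.

Consider the measures $\pi_*\MA(\omega_\Lambda^{[j]},\pi^*\CL_\bullet)$. For $j=0$ they equal $\MA(\CL_\bullet)$ by Corollary \ref{cor:MA}. For $j\ge1$ they satisfy \eqref{eq:BT}, because \eqref{eq:sym} gives
\[
c_1(\omega_\Lambda)\cap[\pi^*D]=c_1(\pi^*L_\Lambda)\cap[\pi^*D]+c_1(\CO(\pi^*D))\cap[D_\Lambda].
\]
A measure is determined by the integrals of the $f_D$. Thus $\MA_j(\CL_\bullet)$ exists and equals this pushforward. The last assertion follows from the definition of the energy.
\end{proof}

\subsection{Proof of Theorem \ref{thm:change}}
On a common model, $\omega_\Lambda$ and $\omega_{\Lambda'}$ differ by a vertical divisor and have the same hermitian metric. The identity $a^{d+1}-b^{d+1}=(a-b)\sum_j a^jb^{d-j}$ gives
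\[
h(\Sh,\Lambda)-h(\Sh,\Lambda')=\frac1{[E:\BQ]}\sum_p\sum_{\iota:E\to\BC_p}\En_\iota(\omega_\Lambda,\omega_{\Lambda'})\log p.
\]
The same formula holds for $\Fl$. At each $\iota$, we have
\begin{align*}
\En(\omega_\Lambda,\omega_{\Lambda'})
&=\En(\omega_\Lambda,\pi^*L_\Lambda)+\En(\pi^*L_\Lambda,\pi^*L_{\Lambda'})-\En(\omega_{\Lambda'},\pi^*L_{\Lambda'})\\
&=e_\iota(\Lambda)+\En(L_\Lambda,L_{\Lambda'})-e_\iota(\Lambda').
\end{align*}
Here the second equality follows from Proposition \ref{prop:local} and Corollary \ref{cor:MA}. Summing over $p$ and $\iota$ proves the theorem. \qed

\begin{remark}
Suppose that $\iota(E)\subset\BQ_p$, and that $A_\Lambda$ is generically ordinary on the special fiber of some normal model. An ordinary $p$-divisible group has a rational Hodge--Tate filtration. So $\MA_d$ is a probability measure on $\Fl(\BQ_p)$, invariant under the stabilizer of $\Lambda_p$. In the hyperspecial case there is only one such measure. If $G_{\BQ_p}$ is split and the stabilizer is parahoric, its orbits on $\Fl(\BQ_p)$ are indexed by a double quotient of the Weyl group. This is the double quotient that indexes the irreducible components of the local model in \cite[Theorem 1.4]{HY}.
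\end{remark}

\section{The hyperspecial case}

In this section, we assume that the closure $\CG$ of $G_{\BQ_p}$ in $\GL(\Lambda_p)$ is reductive. For a given $\Lambda$, this holds for all but finitely many $p$.

\subsection{Main result}\label{sec:3.1}
Let $T$ be the abstract Cartan torus of $G$ and $W_0$ its absolute Weyl group. Let $W_M\subset W_0$ be the stabilizer of $\mu\in X_*(T)$. Put $R=\Sym X^*(T)_\BQ$. Let $\partial_\mu$ be the derivation of $R$ with $\partial_\mu\chi=\langle\chi,\mu\rangle$ for $\chi\in X^*(T)$, and let $\lambda=\det V_1\in X^*(T)$.

Let $I\subset R^{W_M}$ be the ideal generated by the invariants $R_+^{W_0}$ of positive degree. Then $R^{W_M}/I$ is the rational Chow ring of $\Fl$, and $\lambda$ maps to $c_1(L)$. Write $\int_\Fl$ for the degree map. For dimension reasons, we can write
\begin{equation}\label{eq:ideal}
\lambda^{d+1}=\sum_ib_if_i,
\end{equation}
where $f_i\in R^{W_0}$ is homogeneous of degree $d_i\ge1$ and $b_i\in R^{W_M}$ is homogeneous of degree $d+1-d_i$.

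Put $\sV=R_+^{W_0}/(R_+^{W_0})^2$. Define a graded endomorphism $\epsilon$ of $\sV$ by
\[
\epsilon(f)=\frac1{(d+1)\deg L^d}\sum_i\Bigl(\int_\Fl b_i\,\partial_\mu f\Bigr)f_i.
\]
This is well defined because $\partial_\mu$ maps $(R_+^{W_0})^2$ into $I$. Since $R^{W_M}$ is free over $R^{W_0}$, we have $I/I^2=(R^{W_M}/I)\otimes\sV$. So $\epsilon$ does not depend on the choice of \eqref{eq:ideal}. Let $\sigma$ be the arithmetic Frobenius of $\breve\BQ_p$, acting on $X^*(T)$.

\begin{theorem}\label{thm:hyp}
We have
\[
e_\iota(\Lambda)=\frac g{p-1}-\sum_{j\ge1}\sum_{n\ge1}p^{-jn}\tr(\epsilon\,\sigma^n\mid\sV_j).
\]
\end{theorem}

The endomorphism $\epsilon$ commutes with $\Gal(\bar\BQ/E)$. Let $\bar\epsilon$ be the average of its conjugates under $\Gal(\bar\BQ/\BQ)$. Then $\gamma\mapsto\tr(\bar\epsilon\gamma\mid\sV_j)$ is a class function on $\Gal(\bar\BQ/\BQ)$. Write it as $\sum_\chi m_{j,\chi}\,\chi$, where $\chi$ runs over the irreducible Artin characters. Recall that
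\[
L_p'(s,\chi)/L_p(s,\chi)=-\sum_{n\ge1}\chi(\sigma^n)p^{-ns}\log p.
\]
Averaging Theorem \ref{thm:hyp} over $\iota$, we obtain the following.

\begin{corollary}\label{cor:euler}
We have
\[
e_p(\Lambda)\log p=-g\,\frac{\zeta_p'(1)}{\zeta_p(1)}+\sum_{j,\chi}m_{j,\chi}\,\frac{L_p'(j,\chi)}{L_p(j,\chi)}.
\]
\end{corollary}

The terms with $j\ge2$ are summable over $p$. Those with $j=1$ can be regularized as in \cite{Col}. With any fixed regularization, Theorem \ref{thm:change} says that $h(\Sh,\Lambda)-h(\Fl,\Lambda)-\sum_pe_p(\Lambda)\log p$ is independent of $\Lambda$.

The proof of Theorem \ref{thm:hyp} goes as follows. In \S\ref{sec:3.2}, we attach intersection numbers to torsion $\CO^+$-modules. In \S\ref{sec:3.3} and \S\ref{sec:3.4}, we compute them for the cokernel of the period map in an arbitrary representation of $\CG$. In \S\ref{sec:3.5}, we use \eqref{eq:ideal} to pass to the Hodge bundle.

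\subsection{Torsion modules}\label{sec:3.2}
By a \emph{torsion module} on $\CS$ we mean the cokernel of a map of finite locally free $\CO^+$-modules that becomes an isomorphism after inverting $p$, or a module that is locally of this form. By \S\ref{sec:1.3}, a torsion module $N$ descends to a coherent sheaf of projective dimension at most one on some $\CX$, supported on $\CX_k$. Let
\[
\ch_j(N)\in A_{d+1-j}(\CX_k)_\BQ
\]
be its localized Chern character in degree $j$, capped with $[\CX]$ \cite[\S18.1]{Ful}. If $\beta$ is a polynomial of degree $d+1-j$ in Chern classes of vector bundles on $\CX_k$, put
\[
\langle\beta,N\rangle_j=\deg(\beta\cap\ch_j(N))/\deg\omega^d.
\]
This does not change when $\CX$ is enlarged.

A short exact sequence of torsion modules descends to an exact sequence on a large model. Indeed, the surjection descends, its kernel commutes with pullback because there is no higher Tor, and an isomorphism in the limit is an isomorphism on a large model. Hence $\langle\beta,N\rangle_j$ is additive in $N$. If $N$ is a vector bundle on an effective vertical divisor $D$, and $t=c_1(\CO(D))$, then by \cite[Corollary 18.1.2]{Ful}
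\begin{equation}\label{eq:RR}
\sum_j\ch_j(N)=\ch(N|_D)\,\frac{1-e^{-t}}{t}\cap[D].
\end{equation}

\begin{lemma}\label{lem:frob}
Let $N$ be a torsion module killed by $p^{1/p}$, and let $F^*N$ be its pullback by the Frobenius of $\CO^+/p$. Then $\langle\beta,F^*N\rangle_j=p^j\langle\beta,N\rangle_j$.
\end{lemma}

\begin{proof}
The stalks of $\CO^+/p$ are quotients of valuation rings. So locally $N\cong\bigoplus_{i=1}^r\CO^+/a_i$, with $a_1\mid a_2\mid\dots\mid a_r\mid p^{1/p}$. Allowing units among the $a_i$, we may take $r$ constant. Put $a_0=1$. The ideals $(a_i)$ are determined by the Fitting ideals of $N$, so they define vertical divisors $D_i$.

The quotient $a_{i-1}N/a_iN$ is a vector bundle on $D_i-D_{i-1}$. The corresponding quotient for $F^*N$ is its Frobenius pullback, a vector bundle on $p(D_i-D_{i-1})$. In \eqref{eq:RR}, this multiplies the degree $a$ part of the Chern character by $p^a$, and it multiplies $t$ and $[D]$ by $p$. The lemma follows.
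\end{proof}

\subsection{The prismatic torsor}\label{sec:3.3}
Realize $T$ as a maximal torus of $\CG$. Then $\mu$ is defined over $\breve\BZ_p$, and so are models $\CM\subset\CP$ of $M\subset P$. The closure of $\Fl$ in $\Gr(\Lambda_p)$ is $\CG/\CP$.

Let $\Spa(B,B^+)\subset\CS$ be good, and put $A=W(B^{\flat+})$, with its Frobenius automorphism $\varphi$. Put
\[
\varepsilon=(1,\zeta_p,\zeta_{p^2},\dots),\qquad\nu=[\varepsilon^{1/p}]-1,\qquad\xi=\varphi(\nu)/\nu.
\]
Then $A/\xi=B^+$. Let $\BM$ be the first prismatic cohomology of the abelian scheme $A_\Lambda$ over $B^+$, relative to the prism $(A,\xi)$. It is a finite projective $A$-module, compatible with restriction to smaller good affinoids. We need the following standard properties.
\begin{enumerate}
\item[(a)] There are $\varphi$-equivariant inclusions $\nu(\Lambda_p\otimes A)\subset\BM\subset\Lambda_p\otimes A$.
\item[(b)] We have $\xi\BM\subset\varphi(\BM)\subset\BM$. The map $\BM/\xi\to\BM/\varphi(\BM)$ is the restriction of the Hodge--Tate surjection, and its target is $(\zeta_p-1)\Omega_\Lambda$. Here $\Omega_\Lambda$ is the module of invariant differentials over $B^+$.
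\end{enumerate}
At geometric points, (a) is the \'etale comparison of \cite[Theorem 14.5]{BMS} in degree one, twisted by $\varphi^{-1}$. In general, the comparison holds over $W(B^\flat)$ by \cite[Theorem 9.1]{BS}. The inclusions follow because $B^{\flat+}=B^{\flat\circ}$, so that membership in $A$ can be tested at geometric points of rank one. Property (b) is the Hodge--Tate comparison, together with the description of the image of Frobenius; see \cite[\S4.5]{ALB} and \cite[Theorem 15.3]{BS}. The factor $\zeta_p-1$ compares the Breuil--Kisin twist with the Tate twist, since $[\varepsilon]-1\equiv(\zeta_p-1)\xi$ modulo $\xi^2$.

\begin{lemma}\label{lem:torsor}
The trivial $\CG$-torsor over $A[1/\nu]$ extends uniquely to a $\CG$-torsor $\CT$ over $A$ whose associated module $\CT(\Lambda_p)$ is $\BM$. The filtration in (b) reduces $\CT\otimes B^+$ to $\CP$. In a local trivialization compatible with this reduction, $\varphi^*\CT=\CT\cdot\mu(\xi)$.
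\end{lemma}

\begin{proof}
Locally $\BM=\gamma(\Lambda_p\otimes A)$ with $\gamma\in\GL(\Lambda_p)(A[1/\nu])$. We must show that the image of $\gamma$ in $\CG\backslash\GL(\Lambda_p)$ is an $A$-point. This quotient is affine because $\CG$ is reductive \cite[Theorem 9.4.1]{Alp}. Its functions have the form $h\mapsto s(hw)$, where $w$ lies in a finite free representation $U$ of $\GL(\Lambda_p)$ and $s:U\to\BZ_p$ is $\CG$-invariant. So it suffices to show that $s$ maps the module $U(\BM)$ associated with $\BM$ into $A$.

This can be checked at geometric points of rank one. By Fargues's theorem \cite[Theorem 4.28]{BMS}, finite free Breuil--Kisin--Fargues modules are equivalent to pairs consisting of a finite free $\BZ_p$-module and a $B_{\mathrm{dR}}^+$-lattice. The lattice attached to $\varphi^*\BM$ is determined by the Hodge--Tate filtration, which is a point of $\Fl$. It is therefore a translate of $V\otimes B_{\mathrm{dR}}^+$ by an element of $G(B_{\mathrm{dR}})$. Hence $s$ is a morphism of pairs, and the integrality follows.

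The submodule $\varphi(\BM)/\xi\BM$ is a direct summand of $\BM/\xi$. It gives a section of the Grassmannian bundle over $B^+$. This section lies in the closed subscheme $\CT/\CP$ after inverting $p$, hence over $B^+$. This is the reduction to $\CP$.

Over a strict henselization of $A$ at a maximal ideal, a trivialization of the reduction lifts to a trivialization of $\CT$. In it, $\varphi(\BM)=\mu(\xi)\BM$. Thus $\varphi^*\CT$ and $\CT\cdot\mu(\xi)$ are reductions to $\CG$ of the same module. They agree after inverting the non-zero-divisor $\xi\nu$, so they are equal.
\end{proof}

Let $\CH$ be the $\CM$-torsor over $\CO^+$ obtained from this reduction. Let $\CH'$ be the pullback by $\pi$ of the tautological $\CM$-torsor on $\CG/\CP$. Both become $\CE$ after inverting $p$. By \S\ref{sec:1.3}, the lattices $\CH(\Lambda_p)$ and $\CH'(\Lambda_p)$ descend to a normal model $\CX$. So do the torsors: $\GL(\Lambda_p)/\CM$ is affine, and a function on the generic fiber of an open subset of $\CX$ is integral if it lies in $\CO^+$. By (b),
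\[
\CH(\lambda)=(\zeta_p-1)^g\,\omega_\Lambda,\qquad\CH'(\lambda)=\pi^*L_\Lambda.
\]
Hence Proposition \ref{prop:local} gives
\begin{equation}\label{eq:twist}
e_\iota(\Lambda)=\frac g{p-1}+\En\bigl(\CH(\lambda),\CH'(\lambda)\bigr).
\end{equation}

For $b\in R^{W_M}$, we write $b(\CH)$ for the corresponding characteristic class. If $b$ has degree $d$, then
\begin{equation}\label{eq:chern}
\frac{\deg(b(\CH)\cap[\CX_k])}{\deg\omega^d}=\frac{1}{\deg L^d}\int_\Fl b.
\end{equation}
Indeed, the left side depends only on the generic fiber $\CE$. So we may replace $\CH$ by $\CH'$ and apply Theorem \ref{thm:prop}.

\subsection{Iterating Frobenius}\label{sec:3.4}
Let $U$ be a representation of $\CG$ on a finite free $\breve\BZ_p$-module, defined over a finite unramified extension of $\BZ_p$. Put $\ch_j(U)=\sum_\chi\chi^j/j!\in R^{W_0}$, where $\chi$ runs over the weights of $U$ with multiplicity.

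We call $U$ \emph{polynomial} if its matrix coefficients are polynomials in those of $\Lambda_p$. For any $U$, the twist $U\otimes(\det\Lambda_p)^m$ is polynomial for large $m$, and its character $\ch_j$ is a polynomial in $m$. The $\ch_j(U)$ for arbitrary $U$ span $R_j^{W_0}$. Hence so do those with $U$ polynomial.

If $U$ is polynomial, then the weights of $\mu$ on $U$ are nonnegative, and $\CT(U)\subset U\otimes A$ by (a). Define the torsion module
\[
N(U)=(U\otimes\CO^+)\big/(\CT(U)/\xi).
\]

\begin{proposition}\label{prop:series}
Let $U$ be polynomial, let $j\ge1$, and let $b\in R^{W_M}$ have degree $d+1-j$. Then
\[
\langle b(\CH),N(U)\rangle_j=\frac1{\deg L^d}\sum_{n\ge1}p^{-jn}\int_\Fl b\,\partial_\mu\bigl(\sigma^n\ch_j(U)\bigr).
\]
\end{proposition}

\begin{proof}
For $n\ge0$, put $\xi_n=\varphi^{-n}(\xi)$, $\nu_n=\varphi^{-n}(\nu)$ and $\CT_n=(\varphi^{-n})^*\CT$. Since $\varphi$ is $\sigma$-linear, we have
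\[
\CT_n(U)=(\varphi^{-n})^*\bigl(\CT(\sigma^nU)\bigr)\subset U\otimes A.
\]
Let $J_n(U)$ be the cokernel of this inclusion. By (a), it is killed by $\nu_n^r$ for some $r$ independent of $n$. Put $N_n(U)=J_n(U)/\xi$. These modules glue to torsion modules on $\CS$, and $N_0(U)=N(U)$.

We first compare $N_{n-1}(U)$ with $N_n(U)$. For a polynomial representation $U'$, write $U'_a$ for the part of $\mu$-weight $a$. By Lemma \ref{lem:torsor}, the submodule $(\varphi^*\CT)(U')$ of $\CT(U')$ is locally $\bigoplus_a\xi^aU'_a\otimes A$. Filter the quotient by powers of $\xi$, and then by means of the reduction to $\CP$. The graded pieces are the bundles $\CH(U'_a)$ over $A/\xi$, each occurring $a$ times. The sum of their Chern characters in degree $j-1$ is $(\partial_\mu\ch_j(U'))(\CH)$.

Take $U'=\sigma^nU$ and pull back by $\varphi^{-n}$. We see that $\CT_{n-1}(U)\subset\CT_n(U)$, and that the quotient is filtered by finite projective $A/\xi_n$-modules. For $n\ge1$, the element $\xi$ is not a zero divisor on $A/\xi_n$, and $A/(\xi,\xi_n)=B^+/p^{1/p^n}$. The map induced by $\varphi^n$ on this ring is the $p^n$-th power map $B^+/p^{1/p^n}\to B^+/p$.

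It follows that the kernel of the surjection $N_{n-1}(U)\to N_n(U)$ is filtered by vector bundles on the principal divisor $p^{-n}\dv p$. Their pullbacks by the $n$-th power of Frobenius are the above bundles $\CH(U'_a)$ modulo $p$. So their Chern characters in degree $j-1$ are $p^{-n(j-1)}$ times those of the $\CH(U'_a)$. Now \eqref{eq:RR} and \eqref{eq:chern} give
\[
\langle b(\CH),N_{n-1}(U)\rangle_j-\langle b(\CH),N_n(U)\rangle_j
=\frac{p^{-jn}}{\deg L^d}\int_\Fl b\,\partial_\mu\bigl(\sigma^n\ch_j(U)\bigr).
\]

It remains to show that $\langle b(\CH),N_n(U)\rangle_j$ tends to $0$. The image of $\nu_n$ in $\CO_C^\flat$ has valuation $1/(p^n(p-1))$, while the image of $\xi$ has valuation $1$. So for large $n$ we can write $\xi=cp+c'\nu_n^r$ in $W(\CO_C^\flat)$. Mapping to $W(k)$ shows that $c$ is a unit. Thus $(\xi,\nu_n^r)=(p,\nu_n^r)$ and $N_n(U)=J_n(U)/p$. For large $n$, this module is also killed by $p^{1/p}$.

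Since $\varphi^*J_{n+1}(U)=J_n(\sigma U)$, we get $F^*N_{n+1}(U)=N_n(\sigma U)$ for large $n$. Choose $s\geq1$ with $\sigma^sU\cong U$. Lemma \ref{lem:frob} gives
\[
\langle b(\CH),N_{n+s}(U)\rangle_j=p^{-js}\langle b(\CH),N_n(U)\rangle_j
\]
for large $n$. This completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hyp}}\label{sec:3.5}
We use the splitting principle for $\CH$ and $\CH'$ simultaneously. Their full flag bundles over $\CX$ have the same generic fiber. Let $\CY$ be its closure in their fiber product over $\CX$, and let $q:\CY\to\CX$ be the projection. Each $\chi\in X^*(T)$ gives two line bundles on $\CY$, which differ by a vertical divisor:
\[
\CL_\chi=\CL'_\chi(D_\chi).
\]
Let $x$ and $x'$ be the ring homomorphisms on $R$ with $x(\chi)=c_1(\CL_\chi)$ and $x'(\chi)=c_1(\CL'_\chi)$. Define a linear map $\delta:R\to A_*(\CY_k)_\BQ$ by
\[
\delta(\chi_1\cdots\chi_n)=\sum_{i=1}^nx(\chi_1\cdots\chi_{i-1})\,x'(\chi_{i+1}\cdots\chi_n)\cap[D_{\chi_i}].
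\]
By \eqref{eq:sym}, the right side does not change when two adjacent factors are interchanged. So $\delta$ is well defined, and
\begin{equation}\label{eq:leibniz}
\delta(ab)=x(a)\cap\delta(b)+x'(b)\cap\delta(a).
\end{equation}

Choose a homogeneous $\rho\in R$ representing the class of a point on the full flag variety of $M$. Then $q_*(x(\rho)\cap[\CY])=[\CX]$, as one sees on the generic fiber. Intersection with a Cartier divisor and localized Chern characters commute with Chern classes and with proper pushforward. So a number of the kind considered above can be computed on $\CY$ by inserting $x(\rho)$.

The class $x'(\lambda)^{d+1}$ acts as zero on $A_*(\CY_k)_\BQ$, since it is pulled back from $(\CG/\CP)_k$. Thus \eqref{eq:leibniz} gives
\begin{equation}\label{eq:energy}
\deg\delta(\rho\lambda^{d+1})=(d+1)\deg\omega^d\cdot\En\bigl(\CH(\lambda),\CH'(\lambda)\bigr).
\end{equation}

We compute the left side from \eqref{eq:ideal}. By \S\ref{sec:3.4}, we may assume that $f_i=\ch_{d_i}(U_i)$ with $U_i$ polynomial. On $\CX_k$, the bundle $\CH'(U_i)$ is the graded bundle of a filtration of a trivial bundle. So $x'(f_i)$ acts as zero, and
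\[
\delta(\rho b_if_i)=x(\rho b_i)\cap\delta(f_i).
\]

The inclusion $\CT(U_i)/\xi\subset U_i\otimes\CO^+$ respects the filtrations by subbundles given by the two reductions to $\CP$, because these agree after inverting $p$. Hence $\CH(U_i)\subset\CH'(U_i)$, and the quotient $N_i'$ has the same localized Chern character as $N(U_i)$. For the same reason, $q^*N'_i$ is filtered by the modules $\CL'_\chi/\CL_\chi$, where $\chi$ runs over the weights of $U_i$. By \eqref{eq:RR}, the localized Chern character of $\CL'_\chi/\CL_\chi$ is $-\delta(e^\chi)$. Therefore $\delta(f_i)=-\ch_{d_i}(q^*N'_i)$, and
\[
\deg\delta(\rho b_if_i)=-\deg\omega^d\cdot\langle b_i(\CH),N(U_i)\rangle_{d_i}.
\]

Combining this with \eqref{eq:energy} and Proposition \ref{prop:series}, we obtain
\begin{align*}
\En\bigl(\CH(\lambda),\CH'(\lambda)\bigr)
&=-\frac1{(d+1)\deg L^d}\sum_i\sum_{n\ge1}p^{-d_in}\int_\Fl b_i\,\partial_\mu(\sigma^nf_i)\\
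&=-\sum_{j\ge1}\sum_{n\ge1}p^{-jn}\tr(\epsilon\,\sigma^n\mid\sV_j).
\end{align*}
The theorem now follows from \eqref{eq:twist}. \qed

\subsection{Examples}

\begin{example}
Take an elliptic curve with complex multiplication by a maximal order, and let $p$ be inert. Then $d=0$, $g=1$, and $\sigma$ interchanges the two weights of $V$. Hence
\[
e_\iota(\Lambda)=\frac1{p-1}-\frac1{p^2-1}=\frac p{p^2-1}.
\]
This is the classical valuation of the Hodge--Tate period of a Lubin--Tate group of height two.
\end{example}

\begin{example}
Take a Shimura curve over $\BQ$, so that $g=2$ and $\lambda=2\chi_1$. Here $\chi_0,\chi_1$ are the weights of the standard representation of $\GL_2$. With $f_1=\chi_0+\chi_1$ and $f_2=\chi_0\chi_1$, we have $\lambda^2=4\chi_1f_1-4f_2$. One finds that $\epsilon$ is the identity, so
\[
e_p(\Lambda)=\frac1{p-1}-\frac1{p^2-1}.
\]
The sum over all $p$ of $-\log p/(p^2-1)$ is $\zeta'(2)/\zeta(2)$. By the functional equation, this accounts for the term $-\zeta'(-1)/\zeta(-1)$ in the normalized volume computed in \cite{KRY}.
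\end{example}

\begin{example}
Let $G$ be a unitary similitude group of signature $(1,n-1)$, defined by a division algebra of degree $n$ over an imaginary quadratic field. Let $V$ be that algebra, so that $g=n^2$, and let $p$ be split. Let $\chi_1,\dots,\chi_n$ be the standard weights, with $\langle\chi_i,\mu\rangle=1$ only for $i=1$. Let $c_j$ be their elementary symmetric functions and $c$ the similitude character. Then
\[
\lambda=2n\chi_1+n\bigl((n-1)c-c_1\bigr),\qquad
\chi_1^n=\sum_{j=1}^n(-1)^{j-1}\chi_1^{n-j}c_j.
\]
Since $\partial_\mu c_j\equiv(-\chi_1)^{j-1}$ modulo $I$, Theorem \ref{thm:hyp} gives
\[
e_\iota(\Lambda)=\frac{2n}{p-1}-2\sum_{j=1}^n\frac1{p^j-1}.
\]
\end{example}

\end{document}
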